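\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,a4wide}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\hor}{\mathrm{h}}
\newcommand{\ver}{\mathrm{v}}
\newcommand{\Mat}{\mathcal{M}}
\newcommand{\tM}{\widetilde{M}}
\newtheorem{theorem}{\rm\bf Theorem}[section]
\newtheorem{lemma}[theorem]{\rm\bf Lemma}
\newtheorem{corollary}[theorem]{\rm\bf Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\rm\bf Definition}
\newtheorem*{Remark}{\rm\bf Remark}

\title[Closed Finsler manifolds of scalar flag curvature]{The Theorems of Schur and Beltrami \\ on Closed Finsler Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the structure of closed Finsler manifolds of scalar flag curvature in dimension $n\ge 3$, with no assumption on the sign of the curvature or on the form of the metric. Up to a closed one-form, such a metric is hyperbolic, or locally Minkowski, or is covered by a metric on the standard sphere whose geodesics all refocus at a fixed distance.

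As a consequence, Beltrami's theorem, which fails locally in Finsler geometry, holds on closed manifolds whenever the fundamental group is infinite or the geodesics are reversible: a metric has scalar flag curvature if and only if it has the geodesics of a Riemannian space form.

The proofs start from the observation that the variation of the Jacobi equation can be integrated in closed form. Without conjugate points, this produces a hyperbolic metric or a flat connection. With conjugate points and reversible geodesics, we fill the geodesics with holomorphic discs and use the Finsler metric to show that the resulting complex manifold is K\"ahler, and then that it is $\CP^n$.
\end{abstract}

\maketitle

\section{Introduction}

Throughout this paper, a \emph{Finsler metric} on a connected manifold $M$ is a function $F:TM\to[0,\infty)$ which is smooth and positive off the zero section, positively homogeneous of degree one, and such that $g_{ij}=\frac12(F^2)_{y^iy^j}$ is positive definite. It is \emph{reversible} if it coincides with $\check F(x,y)=F(x,-y)$. Two metrics \emph{have the same geodesics} if their geodesics agree as oriented unparametrized curves. We say that $F$ has \emph{reversible geodesics} if $F$ and $\check F$ have the same geodesics.

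\begin{definition}
The metric $F$ has \emph{scalar flag curvature} if the curvature of a flag depends only on its pole. Equivalently, its Riemann curvature is
$$
R^i{}_k=K\,(F^2\delta^i_k-FF_{y^k}y^i)
$$
for some function $K=K(x,y)$, homogeneous of degree zero in $y$.
\end{definition}

For a Riemannian metric of dimension $n\ge3$, this condition means that the curvature is constant (Schur), or again that the geodesics are straight lines in suitable local coordinates (Beltrami). Both statements fail for Finsler metrics. Every smooth solution of Hilbert's fourth problem has scalar flag curvature, usually non constant, and there are metrics of constant flag curvature that are not locally projectively flat \cite{BRS}. The description of the metrics of scalar flag curvature is an old problem, going back to Berwald \cite{Be}; see \cite{CS} for an account.

Matveev and Troyanov \cite{MT} solved a series of global Finslerian problems by attaching to $F$ a classical structure, the Binet-Legendre metric. Among other things they classified the closed non Riemannian conformally flat Finsler manifolds. We treat the projective counterpart of that question, scalar flag curvature being the vanishing of the projective Weyl curvature. Here the classical structure will be extracted from the Jacobi equation.

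\begin{theorem}\label{th.main}
Let $(M,F)$ be a closed Finsler manifold of scalar flag curvature and of dimension $n\ge3$. Then $F=F_0+\beta$, where $\beta$ is a closed one-form and $F_0$ is a Finsler metric of one of the following types.
\begin{enumerate}[a)]
\item $F_0$ is a Riemannian metric of constant negative curvature.
\item $F_0$ is locally Minkowski.
\item The universal cover $\tM$ is diffeomorphic to the standard sphere $S^n$. There are a number $\ell>0$ and an isometry $a$ of $(\tM,F_0)$ such that every unit speed geodesic $\gamma$ of $(\tM,F_0)$ minimizes on $[0,\ell]$ and satisfies $\gamma(t+\ell)=a(\gamma(t))$.
\end{enumerate}
\end{theorem}

Adding a closed one-form does not change the geodesics, and therefore preserves the class of metrics of scalar flag curvature. Cases (a) and (b) are thus a complete list of these metrics when $\pi_1(M)$ is infinite. In case (c) we call $a$ the \emph{antipodal map}, and we prove the following.

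\begin{theorem}\label{th.sphere}
Suppose that we are in case (c).
\begin{enumerate}[a)]
\item If $a$ is an involution, then $\tM/a$ has a totally real $C^1$ embedding in $\CP^n$ for which the geodesics bound holomorphic discs whose interiors foliate the complement of $\tM/a$.
\item If $F$ has reversible geodesics, then $a$ is an involution and $F$ has the same geodesics as a Riemannian metric of constant positive curvature on $M$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor.beltrami}
Let $(M,F)$ be a closed Finsler manifold of dimension $n\ge 3$. Assume that $\pi_1(M)$ is infinite or that $F$ has reversible geodesics. Then the following conditions are equivalent.
\begin{enumerate}[a)]
\item $F$ has scalar flag curvature.
\item $F$ is locally projectively flat.
\item $F$ has the same geodesics as a Riemannian metric of constant curvature on $M$.
\end{enumerate}
\end{corollary}

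\begin{proof}
The implications (c) $\Rightarrow$ (b) $\Rightarrow$ (a) are classical, see \eqref{eq.proj}. The Binet-Legendre metric of a locally Minkowski metric is flat and has the same geodesics \cite{MT}. So (a) $\Rightarrow$ (c) follows from the two theorems.
\end{proof}

Let us compare these statements with earlier work.
\begin{enumerate}[(1)]
\item Akbar-Zadeh \cite{AZ} proved that a closed Finsler manifold of \emph{constant} flag curvature $K$ is Riemannian if $K<0$ and locally Minkowski if $K=0$.
\item Mo and Shen \cite{MS} proved that a metric of \emph{negative} scalar flag curvature on a closed manifold of dimension $n\geq 3$ is a Randers metric. This is the closest result known to us. Theorem \ref{th.main} removes the sign condition and says which Randers metrics occur.
\item \'Alvarez Paiva and Barbosa Gomes \cite{AG} obtained conclusion (b) of Theorem \ref{th.main} for metrics which are \emph{assumed} to have the geodesics of a closed flat manifold.
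\item Bryant \cite{Br2} proved that a metric on $S^2$ with $K=1$ and reversible geodesics is projectively flat, and Kim and Min \cite{KM} treated reversible metrics with $K=1$ in all dimensions. Corollary \ref{cor.beltrami} gives Bryant's conclusion for all $n\geq 3$, even if $K$ is not constant.
\item The construction behind Theorem \ref{th.sphere} is modelled on that of LeBrun and Mason \cite{LM1,LM2}. For $n=3$ the space of geodesics is a self-dual four-manifold of split signature, and the theorem is close to the results of \cite{LM2}. What allows us to work in every dimension is a K\"ahler form built from $F$.
\end{enumerate}

Theorem \ref{th.main} also shows that no Finsler metric of scalar flag curvature exists on $S^2\times S^1$, on $\CP^2$, on an exotic sphere or torus, or on a closed aspherical manifold of dimension $n\geq 3$ which is neither flat nor hyperbolic.

\begin{Remark}
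The hypotheses are needed. Every Finsler surface has scalar flag curvature. Hilbert geometries show that closedness cannot be replaced by completeness in Theorem \ref{th.main}. Katok's metrics on $S^n$ have $K=1$ and are not projectively flat \cite{BRS}, so the assumption in Corollary \ref{cor.beltrami} cannot be dropped. Case (c) contains the infinite dimensional family of metrics whose geodesics are the great circles, which are described by Crofton formulas \cite{AF}. When the geodesics are not reversible, we do not parametrize the metrics in case (c), nor do we decide whether $\pi_1(M)$ acts linearly on the sphere.
\end{Remark}

In Section \ref{sec.variation} we integrate the variation of the Jacobi equation. Sections \ref{sec.noconj} and \ref{sec.conj} deal with metrics without and with conjugate points, and together they prove Theorem \ref{th.main}. Theorem \ref{th.sphere} is proved in Section \ref{sec.discs}. The standard formulas that we use are collected in the appendix.

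\section{The variation of the Jacobi equation}\label{sec.variation}

From now on $(M,F)$ is closed, has scalar flag curvature $K$, and $n\ge3$. We denote by $\pi:SM\to M$ the unit sphere bundle, by $\Phi_t$ the geodesic flow and by $X$ its generator. For $v\in S_xM$, let $H_v\subset T_xM$ be the $g_v$-orthogonal complement of $v$, and let $h$ be the restriction of $g_v$ to $H_v$. A vector $e\in H_v$ has a horizontal lift $e^\hor$ and a vertical lift $e^\ver$ in $T_vSM$. For a function $f$ on $SM$ we write
$$
\delta f(e)=e^\hor f,\qquad \nabla f(e)=e^\ver f .
$$
A dot stands for the covariant derivative along the geodesic flow.

Let $e(t)\in H_{\Phi_t(v)}$ be parallel along the geodesic. Then $j(t)e(t)$ is a Jacobi field if and only if
\begin{equation}\label{eq.jacobi}
j''+K(\Phi_t(v))\,j=0 ,
\end{equation}
and in this case the vector $j\,e^\hor+j'e^\ver$ is carried along the orbit by $d\Phi_t$.

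We split the Cartan tensor $C=\frac14\partial_y^3(F^2)$, seen as a cubic form on $H$, as
$$
C_{abc}=\Mat_{abc}+\iota_ah_{bc}+\iota_bh_{ca}+\iota_ch_{ab},\qquad
\iota=\tfrac1{n+1}\nabla\log\sqrt{\det g}.
$$
The trace-free part $\Mat$ is the \emph{Matsumoto tensor}. The Bianchi identities give the following three relations, see the appendix:
\begin{equation}\label{eq.bianchi}
\delta K=\tfrac13(\nabla K)^{\displaystyle\cdot},\qquad
\ddot\iota+K\iota=-\tfrac13\nabla K,\qquad
\ddot\Mat+K\Mat=0 .
\end{equation}
The first one requires $n\ge 3$.

\begin{lemma}\label{lem.exact}
Let $j$ and $p$ be solutions of \eqref{eq.jacobi}, with constant Wronskian $W=pj'-p'j$. Put $\kappa(t)=\nabla K(e(t))$ and $\iota(t)=\iota(e(t))$. Then
$$
p^2\,dK(j\,e^\hor+j'e^\ver)=\frac{d}{dt}\Big(\tfrac13\,p^2j\kappa-2W(p\iota'-p'\iota)\Big).
$$
\end{lemma}

\begin{proof}
By the first relation in \eqref{eq.bianchi}, the left hand side equals
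$$
p^2\big(\tfrac13j\kappa'+j'\kappa\big)=\tfrac13(p^2j\kappa)'+\tfrac23Wp\kappa .
$$
By the second one, $p\kappa=-3(p\iota'-p'\iota)'$.
\end{proof}

Let $s_v$ be the solution of \eqref{eq.jacobi} with $s_v(0)=0$ and $s_v'(0)=1$. If $s_v(T)\neq0$, there is a unique solution $p_T$ with $p_T(0)=1$ and $p_T(T)=0$. We set $u_T(v)=p_T'(0)$.

\begin{lemma}\label{lem.uT}
On the open set where $s_v(T)\ne0$ we have
\begin{align}
\partial_Tu_T&=s_v(T)^{-2}, & \dot u_T&=-u_T^2-K+s_v(T)^{-2},\label{eq.uT1}\\
\delta u_T+u_T\nabla u_T&=-\tfrac13\nabla K, &
\nabla u_T(e)&=2(\dot\iota-u_T\iota)(e)-\frac{2\,\iota(e(T))}{s_v(T)} .\label{eq.uT2}
\end{align}
\end{lemma}

\begin{proof}
If $c$ is the solution with $c(0)=1$ and $c'(0)=0$, then $u_T=-c(T)/s_v(T)$. This gives the first formula. The second one follows from $u_{T-t}(\Phi_t(v))=p_T'(t)/p_T(t)$.

Now move $v$ in the direction $j(0)e^\hor+j'(0)e^\ver$, keeping $T$ fixed, and let $q$ be the variation of $p=p_T$. Then $q(0)=q(T)=0$ and
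$$
(q'p-qp')'=-p^2\,dK(j\,e^\hor+j'e^\ver).
$$
We integrate over $[0,T]$, using Lemma \ref{lem.exact} and $p'(T)=-1/s_v(T)$. The variation of $u_T$ is found to be
$$
q'(0)=-\tfrac13\,j(0)\kappa(0)+2W\Big(\iota'(0)-u_T\iota(0)-\frac{\iota(T)}{s_v(T)}\Big).
$$
The choices $j=p_T$, with $W=0$, and $j=s_v$, with $W=1$, give \eqref{eq.uT2}.
\end{proof}

\section{On metrics without conjugate points}\label{sec.noconj}

In the absence of conjugate points, the Riccati equation has two limit solutions, introduced by E.~Hopf and studied by Green \cite{Gr}. For a general metric they need not even be continuous. In our situation they turn out to be smooth, and they agree either everywhere or nowhere. This dichotomy replaces the sign conditions of \cite{AZ,MS}.

\begin{theorem}\label{th.noconj}
If $F$ has no conjugate points, then $F=F_0+\beta$ with $\beta$ closed and $F_0$ of type (a) or (b) in Theorem \ref{th.main}.
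\end{theorem}

The functions $u_T$ are now defined on $SM$ for all $T\ne0$. They increase with $T$ on each half-line. Moreover $u_T<u_{T'}$ for $T'<0<T$, since this holds for small $|T|,|T'|$ and no nonzero solution of \eqref{eq.jacobi} vanishes twice. So the $u_T$ with $|T|\ge1$ are uniformly bounded, and the limits
$$
u^+=\lim_{T\to+\infty}u_T\ \le\ u^-=\lim_{T\to-\infty}u_T
$$
exist. By \eqref{eq.uT1} we also have
\begin{equation}\label{eq.L2}
\sup_{v\in SM}\int_{|T|\ge1}s_v(T)^{-2}\,dT<\infty .
\end{equation}

\begin{lemma}\label{lem.smooth}
Both functions $u=u^\pm$ are smooth and satisfy
\begin{equation}\label{eq.u}
\dot u=-u^2-K,\qquad \delta u+u\nabla u=-\tfrac13\nabla K,\qquad \nabla u=2(\dot\iota-u\iota).
\end{equation}
Their difference $w=u^--u^+$ is either everywhere positive or identically zero.
\end{lemma}

\begin{proof}
The system \eqref{eq.u} has the form $du=\Psi(u)$, where $\Psi$ is a polynomial in $u$ whose coefficients are smooth one-forms on $SM$. By Lemma \ref{lem.uT}, for $|T|\geq 1$,
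$$
|du_T-\Psi(u_T)|\le \mathrm{const}\cdot\big(|s_v(T)|^{-1}+s_v(T)^{-2}\big).
$$
By \eqref{eq.L2}, the average of the right hand side over $T\in[N,N+1]$ is uniformly bounded, and it tends to zero at every $v$ as $N\to\pm\infty$. Integrate along a smooth curve $c:[0,1]\to SM$, average over $T$ and apply the dominated convergence theorem. We obtain
$$
u(c(1))-u(c(0))=\int_c\Psi(u).
$$
Thus $u$ solves an ordinary differential equation along every smooth curve. Applying this to the radial curves of a chart, we see that $u$ is smooth and that \eqref{eq.u} holds. Subtracting the equations for $u^-$ and $u^+$ gives
\begin{equation}\label{eq.w}
\dot w=-(u^++u^-)w,\qquad \nabla w=-2w\iota,\qquad \delta w=-2w\big(\dot\iota-(u^++u^-)\iota\big).
\end{equation}
This system is linear in $w$ and $SM$ is connected, which proves the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th.noconj}]
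We shall use the following observation of Mo and Shen \cite{MS}: by \eqref{eq.bianchi}, the components of $\Mat$ in a parallel orthonormal frame are bounded solutions of \eqref{eq.jacobi}.

\smallskip

\textbf{Case 1.} $w>0$.

Along a geodesic, the functions $\varphi_\pm(t)=\exp\int_0^tu^\pm$ form a basis of solutions of \eqref{eq.jacobi}. Their Wronskian $w\varphi_+\varphi_-$ is constant, and $\varphi_-/\varphi_+=\exp\int_0^tw$. Since $w$ lies between two positive constants, $\varphi_-\to\infty$ and $\varphi_+\to0$ as $t\to+\infty$, and the roles are exchanged as $t\to-\infty$. So \eqref{eq.jacobi} has no nonzero bounded solution, and $\Mat=0$.

By the theorem of Matsumoto and H\=oj\=o \cite{MH}, a Minkowski norm with $\Mat=0$ in dimension $n\ge3$ is a Randers norm. Hence $F=F_0+\beta$, where $F_0$ is Riemannian and $\beta$ is a one-form. For such a metric, $\det g$ is $(F/F_0)^{n+1}$ times a function of $x$, so that $2\iota=\nabla\log(F/F_0)$. Extend $w$ as a function of degree zero. The second equation in \eqref{eq.w} shows that $wF=\lambda(x)F_0$ for a positive function $\lambda$ on $M$. In particular $wF$ is a Riemannian metric.

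Equations \eqref{eq.w} also give $(\nabla w)^{\displaystyle\cdot}=\delta w$. This is the Euler-Lagrange equation of $wF$ along the geodesics of $F$, see the appendix. So $F$ has the same geodesics as a Riemannian metric, and they are reversible. They are then extremals of $\beta=\frac12(F-\check F)$, which means that $d\beta=0$.

It follows that $F_0$ has the same geodesics as $F$. It thus has scalar flag curvature, hence constant curvature by Schur's theorem. This constant is not positive, because $F$ has no conjugate points and $\tM$ is therefore not compact. This settles Case 1.

\smallskip

\textbf{Case 2.} $u^+=u^-=:u$.

Along the geodesic with initial vector $v$, set
$$
\varphi(t)=\exp\int_0^tu,\qquad \sigma(t)=\int_0^t\varphi^{-2}.
$$
The general solution of \eqref{eq.jacobi} is $\varphi\cdot(c_1+c_2\sigma)$. Therefore
$$
u_t(v)=u(v)-\frac1{\sigma(t)},\qquad u_{-t}(\Phi_t(v))=u(\Phi_t(v))+\frac1{\varphi(t)^2\sigma(t)} .
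$$
By Dini's theorem, $u_{-t}$ converges uniformly to $u$ as $t\to+\infty$. We conclude that
\begin{equation}\label{eq.diverge}
\lim_{t\to\pm\infty}\sigma(t)=\pm\infty,\qquad \lim_{t\to+\infty}\varphi(t)^2\sigma(t)=+\infty .
\end{equation}
In particular a solution with $c_2\ne0$ has a zero, and it is then unbounded by \eqref{eq.L2}. The components of $\Mat$ are thus multiples of $\varphi$, that is,
\begin{equation}\label{eq.Mdot}
\dot\Mat=u\Mat .
\end{equation}

Let $G^i$ be the spray coefficients of $F$. We put $U=uF$ and consider the spray
$$
\widetilde G^i=G^i-Uy^i ,
$$
which has the same unparametrized geodesics. We shall prove that it comes from a flat linear connection. Let $D$ be its Berwald covariant derivative, $D_0=y^kD_k$, and $\widetilde B^i{}_{abc}=\widetilde G^i_{y^ay^by^c}$. Lower indices on $F$ and $U$ denote derivatives with respect to $y$.

\smallskip

\emph{The Riemann curvature of $\widetilde G$ vanishes.} Apply \eqref{eq.proj} with $P=-U$. The first equation in \eqref{eq.u} gives $\Xi=-KF^2$. The second one gives $\tau(e)=-3(\delta u+u\nabla u)(e)-\nabla K(e)=0$ for $e\in H$. So $\widetilde R$ vanishes on $H$, and it always vanishes on $y$. Consequently the operators $D_k$ commute.

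\smallskip

\emph{The tensor $F_{ab}$ is parallel.} We have $D_kF=(UF)_k$, and by \eqref{eq.comm},
$$
D_kF_{ab}=(UF)_{kab}+F_i\widetilde B^i{}_{kab}
=UF_{kab}+U_kF_{ab}+U_aF_{bk}+U_bF_{ka}-\frac2F\,L_{kab},
$$
where $L$ is the Landsberg tensor. This expression is totally symmetric, and its contraction with $y$ is zero. On $H$, at a unit vector, we have $F_{ab}=h_{ab}$, $F_{kab}=2C_{kab}$ and $L=\dot C$. There the expression becomes
$$
2(u\Mat-\dot\Mat)_{kab}+\eta_kh_{ab}+\eta_ah_{bk}+\eta_bh_{ka},\qquad \eta=\nabla u-2(\dot\iota-u\iota).
$$
It vanishes by \eqref{eq.u} and \eqref{eq.Mdot}. Thus $D_kF_{ab}=0$.

\smallskip

\emph{The tensor $\widetilde B$ vanishes.} The argument is a variant of Akbar-Zadeh's \cite{AZ}. Set $Q_{abck}=F_{ai}\widetilde B^i{}_{bck}$. Formula \eqref{eq.comm} gives $D_kF_{abc}=Q_{abck}+Q_{back}$. The left hand side is symmetric in $b$ and $c$, so $Q$ is totally symmetric. We obtain successively
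\begin{equation}\label{eq.growth}
D_kF_{abc}=2Q_{abck},\qquad D_0F_{abc}=0,\qquad D_0Q=0,\qquad D_0F_{abck}=-2Q_{abck}.
\end{equation}
The third identity holds because $D_0$ commutes with $D_k$, and the last one follows from \eqref{eq.comm0}.

For a vector $\xi$ not proportional to $y$, let $f_k=\frac{d^k}{d\epsilon^k}\big|_{\epsilon=0}F(x,y+\epsilon\xi)$ and
$$
\Theta(y,\xi)=f_4-\frac{4f_3^2}{3f_2}.
$$
Replacing $\xi$ by $\xi+by$ changes $(f_2,f_3,f_4)$ into $(f_2,\,f_3-3bf_2,\,f_4-8bf_3+12b^2f_2)$, and leaves $\Theta$ unchanged. By homogeneity and the compactness of $M$, it follows that
\begin{equation}\label{eq.bound}
F(y)\,|\Theta(y,\xi)|\le \mathrm{const}\cdot f_2^2 .
\end{equation}

Follow now the geodesic of $\widetilde G$ with unit initial vector $v$, and let $\xi$ be $D$-parallel along it. Since $D_0F=2uF^2$, the speed of this geodesic is $F=\varphi^2$ and its parameter is $\sigma$. By \eqref{eq.growth}, the numbers $f_2$, $f_3$ and $Q(\xi,\xi,\xi,\xi)$ are constant, while
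$$
\Theta=\Theta|_{\sigma=0}-2\,Q(\xi,\xi,\xi,\xi)\,\sigma .
$$
In view of \eqref{eq.diverge} and \eqref{eq.bound}, this forces $Q(\xi,\xi,\xi,\xi)=0$. Hence $Q=0$, and $\widetilde B^i{}_{abc}=y^iT_{abc}$ for a symmetric tensor $T$ annihilated by $y$.

The derivative $\partial_{y^k}\widetilde B^i{}_{abc}$ is symmetric in $k$ and $a$. Modulo $y$, this says that $T(e,\cdot,\cdot)\,e'=T(e',\cdot,\cdot)\,e$ for all $e,e'\in H$. As $\dim H\ge2$, we get $T=0$.

\smallskip

We have shown that $\widetilde G$ is the spray of a flat torsion free linear connection whose parallel transport preserves $F_{ab}$. So parallel transport preserves $F$ up to a linear function. Dually, it preserves the convex bodies
$$
\{p\in T_x^*M \mid p(y)\le F(x,y)\text{ for all }y\}
$$
up to translation. Let $\beta_x$ be the centroid of this body. Then $F_0=F-\beta$ is a Finsler metric preserved by the flat connection, so it is locally Minkowski. It has the same geodesics as $F$, and therefore $\beta$ is closed.
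\end{proof}

\section{On metrics with a pair of conjugate points}\label{sec.conj}

By \eqref{eq.jacobi}, every conjugate point has multiplicity $n-1$. In the Riemannian setting, conjugate loci of constant multiplicity were analysed by Warner \cite{Wa}. Here the refocusing of the geodesics follows directly from Lemma \ref{lem.exact}.

\begin{theorem}\label{th.conj}
If some geodesic of $F$ has a pair of conjugate points, then $F=F_0+\beta$ with $\beta$ closed and $F_0$ of type (c) in Theorem \ref{th.main}.
\end{theorem}

\begin{proof}
We work on $\tM$. Let $T(v)\in(0,\infty]$ be the first positive zero of $s_v$. The set $\{T<\infty\}$ is open and $T$ is smooth there. If $q$ is the variation of $s=s_v$ in a vertical direction $e^\ver$, then Lemma \ref{lem.exact} with $p=j=s$ gives
$$
q(T)s'(T)=\int_0^Ts^2\,dK(s\,e^\hor+s'e^\ver)\,dt=0 .
$$
So $T$ is locally constant on each sphere $S_x\tM$ wherever it is finite. Its finite level sets are therefore open. They are also closed, because $T$ is finite at any of their limit points. Hence $T$ is constant on $S_x\tM$.

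By assumption this constant is finite at some point $x_0$. Any other point $x$ is joined to $x_0$ by a geodesic, and the extension of this geodesic contains a pair of conjugate points. By Sturm's separation theorem, $T$ is finite at $x$ too. Thus $T=\ell(x)$ for a smooth function $\ell$ on $\tM$.

The differential of $\Phi_{\ell(x)}$ sends $e^\ver\in T_vS_x\tM$ to the vertical vector $s_v'(\ell)\,e(\ell)^\ver$. So all the geodesics from $x$ meet at time $\ell(x)$ in one point $a(x)$, and $\Phi_{\ell(x)}:S_x\tM\to S_{a(x)}\tM$ is a local diffeomorphism. It is a diffeomorphism since $n\ge3$.

Collapse the boundary of the ball of radius $\ell(x)$ in $T_x\tM$ to a point. The exponential map induces a map from the resulting sphere to $\tM$. It is a local homeomorphism; at the collapsed point, this is seen in backward polar coordinates around $a(x)$. It is then a covering, hence a homeomorphism. Therefore $a(x)\ne x$, the geodesics from $x$ do not meet before reaching $a(x)$, and they minimize up to that point.

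The map $a$ is smooth and $a(\gamma(t))=\gamma\big(t+\ell(\gamma(t))\big)$ for each unit speed geodesic $\gamma$. The function $t\mapsto t+\ell(\gamma(t))$ has positive derivative, since it preserves the ratio of two independent solutions of \eqref{eq.jacobi}, which is a local diffeomorphism $\R\to\RP^1$. Hence
\begin{equation}\label{eq.da}
da(v)=(1+d\ell(v))\,\Phi_{\ell(x)}(v)\quad\text{for } v\in S_x\tM,\qquad\text{and}\qquad a^*F=F+d\ell .
\end{equation}
In particular $a$ is a local diffeomorphism, and thus a diffeomorphism.

The manifold $\tM$ is the union of the forward ball around $x$ and the backward ball around $a(x)$, both of radius $\ell(x)/2$. The exponential maps are $C^1$ diffeomorphisms from convex bodies onto these balls. By \eqref{eq.da}, the boundaries are glued by the map induced on rays by the linear map $-da$. So $\tM$ is diffeomorphic to the standard sphere.

By \eqref{eq.da}, $a$ is an isometry of $F+\check F$, and therefore of the Binet-Legendre metric of $F+\check F$, which is a smooth Riemannian metric \cite{MT}. The closure $A$ of the group generated by $a$ is thus a compact Lie group acting smoothly on $\tM$. It commutes with the deck transformations. For $b\in A$, the difference $b^*F-F$ is a closed one-form, because this is true for the powers of $a$. The average $F_0$ of $F$ over $A$ therefore descends to $M$ and differs from $F$ by a closed one-form.

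The metric $F_0$ has the same geodesics as $F$, so it has scalar flag curvature and the same map $a$. Since $a$ is an isometry of $F_0$, formula \eqref{eq.da} applied to $F_0$ shows that its function $\ell$ is constant.
\end{proof}

Theorem \ref{th.main} follows from Theorems \ref{th.noconj} and \ref{th.conj}.

\section{Holomorphic discs and Beltrami's theorem on the sphere}\label{sec.discs}

In this section we prove Theorem \ref{th.sphere}. As in the work of LeBrun and Mason \cite{LM1,LM2}, we attach a disc to each geodesic and obtain a closed complex manifold. The integrability of its complex structure reflects a known property of torsion-free path geometries \cite{Gro}. For $K=1$, a K\"ahler structure on the space of geodesics was found by Bryant \cite{Br1}. We shall use three results from complex geometry.
\begin{itemize}
\item[$\circ$] A Lipschitz almost complex structure whose Nijenhuis tensor vanishes almost everywhere admits local holomorphic coordinates of class $C^1$ (Hill and Taylor \cite{HT}).
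\item[$\circ$] On a closed complex manifold, a closed $(1,1)$-current which has continuous local potentials and dominates a Hermitian form is cohomologous to a smooth K\"ahler form (Richberg \cite{Ri}, see also \cite{De}).
\item[$\circ$] A closed complex $n$-manifold $Z$ with an ample line bundle $\mathcal L$ such that $c_1(Z)=(n+1)c_1(\mathcal L)$ is biholomorphic to $\CP^n$ (Kobayashi and Ochiai \cite{KO}).
\end{itemize}

\begin{proof}[Proof of Theorem \ref{th.sphere}(a)]
Let $N=\tM/a$, with the metric induced by $F_0$, which we now call $F$. All geodesics of $N$ are simple closed curves of length $\ell$, and every nonzero real solution of \eqref{eq.jacobi} has exactly one zero modulo $\ell$. The geodesic flow is a free circle action on $SN$. Its quotient $Y$ is a closed manifold, the space of oriented geodesics.

\smallskip

\textbf{Step 1.} \emph{The manifold $Z$.} For $\gamma\in Y$, let $\Delta_\gamma$ be the set of nonzero complex solutions $p$ of \eqref{eq.jacobi} with $\operatorname{Im}(p'\bar p)\ge0$, taken up to a complex factor. It is a closed hemisphere in a complex projective line. Its boundary consists of the real solutions, and we identify it with $\gamma$ by sending a solution to its zero. These discs form a bundle $\widehat Z\to Y$ with boundary $SN$.

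In terms of the coordinate $u=p'/p$, the interior $Z^\circ$ of $\widehat Z$ is the quotient of $SN\times\{\operatorname{Im}u>0\}$ by the circle action generated by
\begin{equation}\label{eq.flow}
X-(u^2+K)\partial_u-(\bar u^2+K)\partial_{\bar u}.
\end{equation}
The coordinate $z=-1/u$ evolves by $\dot z=-1-Kz^2$. The points $(v,z=ir)$ with $0\le r<r_0$ thus form a collar of the boundary, for small $r_0$. We send such a point to the vector $rv\in TN$. Gluing $Z^\circ$ to $\{F<r_0\}\subset TN$ by this map, we obtain a closed smooth $2n$-manifold
$$
Z=Z^\circ\cup N
$$
and a smooth map $\widehat Z\to Z$ whose restriction to the boundary is $\pi:SN\to N$. Each $\Delta_\gamma$ is embedded in $Z$, with boundary $\gamma$.

\smallskip

\textbf{Step 2.} \emph{The complex structure.} For local sections $e$ of $H$, consider the vector fields
$$
E_0=X-(u^2+K)\partial_u,\qquad E_e=e^\hor+u\,e^\ver-\tfrac13\nabla K(e)\,\partial_u .
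$$
Let first $u$ be real. The map $(v,T)\mapsto(v,u_T(v))$ is a diffeomorphism from $SN\times(0,\ell)$ to $SN\times\R$. By Lemma \ref{lem.uT}, it sends $X-\partial_T$ to $E_0$ and $e^\hor+u_Te^\ver$ to $E_e$. The former vectors span the tangent spaces to the fibres of the submersion $(v,T)\mapsto\pi(\Phi_T(v))$. So $E_0$ and the $E_e$ span an involutive distribution.

The coefficients in their bracket relations are read off from the horizontal components, and are therefore polynomials in $u$. Hence these relations remain true for complex $u$. It follows that $E_0$, the $E_e$ and $\partial_{\bar u}$ span an involutive complex distribution of rank $n+1$ on $SN\times\{\operatorname{Im}u>0\}$. It meets its conjugate exactly in the line spanned by \eqref{eq.flow}. It thus descends to the bundle $T^{0,1}$ of a complex structure $J$ on $Z^\circ$, for which the discs are holomorphic.

We compute $J$ in the collar. At $z=ir$ we have $\partial_u=-r^2\partial_z$, and modulo \eqref{eq.flow} the vector $\partial/\partial(\operatorname{Re}z)$ equals $X'=X/(1-Kr^2)$. So $T^{0,1}$ is spanned by $X'+i\partial_r$ and the vectors $e^\hor+\frac{r^2}3\nabla K(e)X'+\frac ire^\ver$. In other words,
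\begin{equation}\label{eq.J}
JX'=\partial_r,\qquad J\big(e^\hor+\tfrac{r^2}3\nabla K(e)\,X'\big)=\tfrac1r\,e^\ver .
\end{equation}
At the point $rv\in TN$, the vectors $X$ and $e^\hor$ are the horizontal lifts of $v$ and $e$, and $\partial_r$ and $\frac1re^\ver$ are their vertical lifts. Thus $J=J_0+r^2J_1$, where $J_0$ sends horizontal lifts to vertical lifts, and the matrix of $J_1$ in the coordinates $(x,y)$ is a smooth function of $(v,r)$. The coefficients $G^i_{y^k}$ of the horizontal distribution are homogeneous of degree one, hence Lipschitz. So $J$ extends to a Lipschitz almost complex structure on $Z$, for which $N$ is totally real. By the theorem of Hill and Taylor, $Z$ is a complex manifold, and its holomorphic charts are $C^1$.

\smallskip

\textbf{Step 3.} \emph{The first Chern class.} A closed geodesic generates $\pi_1(SN)=\pi_1(N)=\Z_2$, so $Y$ is simply connected. The same holds for $Z$, because $N$ has codimension $n\geq 3$. Hence $H^2(Z;\Z)$ has no torsion. The Thom isomorphism $H^k(Z,N)\cong H^{k-2}(Y)$ gives an exact sequence
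$$
0\longrightarrow\Z\cdot\mathsf t\longrightarrow H^2(Z;\Z)\longrightarrow H^2(N;\Z)=\Z_2\longrightarrow0,
$$
where the relative class $\mathsf t$ takes the value $1$ on each disc. So $H^2(Z;\Z)$ is generated by a class $\mathsf g$ with $2\mathsf g=\mathsf t$.

Since $N$ is totally real, the line bundle $(\Lambda^n_\C TZ)^{\otimes2}$ has a preferred trivialization over $N$, up to homotopy. Its relative Chern class is $\mu\,\mathsf t$, where $\mu$ is the Maslov index of $\Delta_\gamma$. The tangent bundle of the disc contributes $2$ to $\mu$.

To find the contribution of the normal bundle, write $T_\gamma Y=H\otimes\mathcal S$, where $\mathcal S$ is the plane of real solutions of \eqref{eq.jacobi}. The natural map from $T_\gamma Y$ to the normal space at $[p]\in\Delta_\gamma$ extends to a complex linear surjection from $T_\g Y\otimes\C$ with kernel $H\otimes p$. In the interior, this is the definition of $E_e$. At a boundary point $\gamma(t)$ it holds because the map is $e\otimes j\mapsto j(t)e(t)$. The normal bundle, with its real subbundle along $\gamma$, is therefore the sum of $n-1$ copies of the restriction of $\mathcal O(1)$ to a hemisphere. Each copy has Maslov index $1$. Hence $\mu=n+1$, and
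\begin{equation}\label{eq.c1}
c_1(Z)=(n+1)\,\mathsf g .
\end{equation}

\smallskip

\textbf{Step 4.} \emph{The K\"ahler form.} Let $\theta=F_{y^i}dx^i$ be the Hilbert form on $SN$. The form $-d\theta$ descends to a symplectic form on $Y$, and we call $\omega$ its pullback to $Z^\circ$. Each subspace $H\otimes p$ is Lagrangian, so $\omega$ has type $(1,1)$. Its kernel is tangent to the discs. By \eqref{eq.J}, on the vector $\zeta=e^\hor+\frac{r^2}3\nabla K(e)X'$ we have
$$
\omega(\zeta,J\zeta)=\frac{h(e,e)}{r}.
$$
Thus $\omega\ge0$ in the collar, and hence on all of $Z^\circ$ since its rank is constant. We must remove the singularity of $\omega$ along $N$ and make it positive along the discs.

Put $d^cf=-df\circ J$. Formula \eqref{eq.J} gives $d^cr=-\theta+r^2\alpha$, where $\alpha$ is the one-form on $SN$ defined by $\alpha(X)=K$, $\alpha(e^\hor)=\frac13\nabla K(e)$ and $\alpha(e^\ver)=0$. On $TN$ it is of the form $\alpha_i(x,y)\,dx^i$ with coefficients of degree zero. Therefore
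$$
dd^cr=\omega+d(r^2\alpha),\qquad |d(r^2\alpha)|\le k_1r,
$$
the norms being taken in a fixed Riemannian metric on $Z$. Moreover, by \eqref{eq.J} there is $k_0>0$ such that
$$
(r\omega+dr\wedge d^cr)(\zeta,J\zeta)\ge k_0|\zeta|^2
$$
for all tangent vectors $\zeta$ at points where $r>0$ is small.

For a small $\varepsilon>0$, choose a smooth convex function $b(r)$ which equals $1-r/\varepsilon$ near $0$, is positive on $[0,2\varepsilon)$ and vanishes for $r\ge2\varepsilon$. On $(0,2\varepsilon)$, convexity gives
$$
0<-b'\le\frac1\varepsilon,\qquad b\le2\varepsilon|b'|,\qquad \frac{1-b}r\ge|b'| .
$$
Let $\rho(r)=\int_r^\infty b$, and define on $Z^\circ$ the closed $(1,1)$-form
$$
\Omega_0=\omega+dd^c\rho=(1-b)\,\omega+|b'|\,dr\wedge d^cr-b\,d(r^2\alpha).
$$
For $0<r<2\varepsilon$ we get
$$
\Omega_0(\zeta,J\zeta)\ge(k_0-4k_1\varepsilon^2)\,|b'|\,|\zeta|^2 .
$$
So if $\varepsilon$ is small, $\Omega_0$ is positive in this region, and uniformly so for $r\le\varepsilon$. Elsewhere it equals $\omega$. Near $N$ we have
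$$
\Omega_0=d\eta,\qquad \eta=-\tfrac r\varepsilon\,\theta-b\,r^2\alpha,
$$
and $\eta$ is a Lipschitz form on $TN$ which vanishes along $N$. Hence $\Omega_0$ is a bounded form, closed as a current on $Z$.

Choose a smooth section of the disc bundle $Z^\circ\to Y$. Let $\psi$ be the squared modulus of the conformal map of each disc onto the unit disc which sends this section to $0$. Multiply $\psi$ by a cutoff function which vanishes near $N$ and equals $1$ outside $\{r<\varepsilon\}$. Then $dd^c\psi$ is positive in all the directions where $\Omega_0$ vanishes. By compactness, $\Omega=\Omega_0+\varepsilon'dd^c\psi$ dominates a Hermitian form when $\varepsilon'>0$ is small. Its local potentials have bounded Laplacian, so they are continuous. By Richberg's theorem, $[\Omega]$ is a K\"ahler class.

Let $\chi$ be a cutoff function equal to $1$ near $N$, with small support. The form $\Omega-d(\chi\eta)$ is smooth and compactly supported in $Z^\circ$. Its integral over a disc is $\int_{\Delta_\gamma}\Omega>0$. So $[\Omega]$ is a positive multiple of $\mathsf t$, and by Kodaira's theorem $\mathsf g$ is the class of an ample line bundle. By \eqref{eq.c1} and the theorem of Kobayashi and Ochiai, $Z$ is biholomorphic to $\CP^n$.
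\end{proof}

\begin{proof}[Proof of Theorem \ref{th.sphere}(b)]
The point $a(x)$ is the first point at which the geodesics from $x$ meet again. If the geodesics are reversible, we thus have $a(a(x))=x$. The metric $F_0+\check F_0$ has the same geodesics as $F$ and is invariant under $a$. We may therefore carry out the above construction with a reversible metric.

The map $(v,u)\mapsto(-v,-u)$ then sends $E_0$ to $-E_0$ and preserves the span of the $E_e$. So $(v,u)\mapsto(-v,-\bar u)$ induces an antiholomorphic involution of $Z^\circ$, which exchanges the discs of opposite geodesics. In the collar it is the map $y\mapsto-y$ of $TN$. It extends to an antiholomorphic involution of $Z\cong\CP^n$ with fixed point set $N$. An antiholomorphic involution of $\CP^n$ with a fixed point is complex conjugation in suitable homogeneous coordinates. We obtain a $C^1$ diffeomorphism
$$
f:N\to\RP^n .
$$

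By the reflection principle, $\Delta_\gamma$ and its mirror image form a rational curve. The class $\mathsf t=2\mathsf g$ takes the value $2$ on it, so this curve is a line. Hence $f$ maps the geodesics of $N$ to the lines of $\RP^n$.

Let us check that $f$ is smooth. Given $x_0\in N$, choose $x_1,x_2$ such that the three points do not lie on one geodesic. To a point $x$ near $x_0$, associate the directions at $x_1$ and $x_2$ of the geodesics through $x$. This is a smooth local embedding into $\mathbb P(T_{x_1}N)\times\mathbb P(T_{x_2}N)$. The same construction applies in $\RP^n$. In these embeddings $f$ is induced by the linear maps $df_{x_1}$ and $df_{x_2}$, so it is smooth.

Lifting $f$, we identify $\tM$ with $S^n$ in such a way that the geodesics are the great circles. By the fundamental theorem of projective geometry, the deck transformations are induced by a finite group of linear maps of $\R^{n+1}$ with determinant $\pm1$. This group preserves a scalar product. The corresponding round metric descends to $M$ and has the same geodesics as $F$.
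\end{proof}

\section*{Appendix. Standard formulas for sprays and Finsler metrics}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

We follow the conventions of \cite{CS,Sh}. The geodesics of a spray $G$ solve $\ddot x^i+2G^i(x,\dot x)=0$. Its Berwald derivative acts on covectors by
$$
D_kT_a=\partial_{x^k}T_a-G^i_{y^k}\partial_{y^i}T_a-G^i_{y^ky^a}T_i ,
$$
and similarly on other tensors. Put $B^i{}_{abc}=G^i_{y^ay^by^c}$. Differentiating the definition gives
\begin{equation}\label{eq.comm}
D_k\,\partial_{y^c}T_{a_1\dots a_m}=\partial_{y^c}D_kT_{a_1\dots a_m}+\sum_{l=1}^mB^i{}_{kca_l}\,T_{a_1\dots i\dots a_m}.
\end{equation}
Since $y^kB^i{}_{kab}=0$, this implies
\begin{equation}\label{eq.comm0}
D_0\,\partial_{y^c}T=\partial_{y^c}D_0T-D_cT .
\end{equation}
The commutator of $D_k$ and $D_l$ is a linear expression in the tensor
$$
R^i{}_{kl}=\tfrac13\big(\partial_{y^l}R^i{}_k-\partial_{y^k}R^i{}_l\big)
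$$
and its $y$-derivative. It therefore vanishes when $R^i{}_k=0$.

\smallskip

Under a projective change $\widetilde G^i=G^i+Py^i$, the Riemann curvature becomes
\begin{equation}\label{eq.proj}
\widetilde R^i{}_k=R^i{}_k+\Xi\,\delta^i_k+\tau_ky^i,\qquad \Xi=P^2-D_0P,\qquad \tau_k=3(D_kP-PP_{y^k})+\Xi_{y^k},
\end{equation}
where $D$ refers to $G$. In particular, if two Finsler metrics have the same geodesics and one of them has scalar flag curvature, then so has the other.

The geodesics of $G$ are extremals of a Lagrangian $\Lambda$, homogeneous of degree one, if and only if $D_0\Lambda_{y^k}=D_k\Lambda$. This condition is linear in $\Lambda$. If $G$ is the spray of $F$ and $\Lambda=wF$, it reads $(\nabla w)^{\displaystyle\cdot}=\delta w$.

\smallskip

Let finally $G$ be the spray of a metric $F$ of scalar flag curvature. Its Landsberg tensor is $L_{abc}=D_0C_{abc}=-\frac12FF_{y^i}B^i{}_{abc}$. It satisfies the identity
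$$
\ddot C_{abc}+KC_{abc}=-\tfrac13\big(\nabla_aK\,h_{bc}+\nabla_bK\,h_{ca}+\nabla_cK\,h_{ab}\big)
$$
on $SM$, see \cite{MS,CS}. The trace and the trace-free part of this identity are the last two relations in \eqref{eq.bianchi}.

The first relation in \eqref{eq.bianchi} is also classical, and we recall its proof. Modulo $y^i$ we have
$$
R^i{}_{kl}\equiv\alpha_l\delta^i_k-\alpha_k\delta^i_l,\qquad \alpha_l=\tfrac13F^2K_{y^l}+KFF_{y^l}.
$$
Let $\varpi_{kl}=D_k\alpha_l-D_l\alpha_k$. The second Bianchi identity says that the cyclic sum of $D_jR^i{}_{kl}$ over $j,k,l$ vanishes. Evaluated on $y$ and on two vectors $e,e'\in H$, it gives
$$
\varpi(y,e)\,e'=\varpi(y,e')\,e .
$$
If $n\ge3$ we may take $e$ and $e'$ linearly independent, so that $\varpi(y,e)=0$. This is the relation $\frac13(\nabla K)^{\displaystyle\cdot}=\delta K$.

\end{document}
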